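\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gap}{Gap}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}

\begin{document}

\title{MINIMAL DYNAMICS, GAP LABELS AND CLASSIFICATION}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the Cantor set, equipped with a free minimal action of $\Z^d$ and an invariant probability measure. Bellissard's gap labelling conjecture asserts that the range of the associated trace on $K_0(C(X)\rtimes\Z^d)$ coincides with the subgroup generated by the measures of clopen sets. We show that this fails in every dimension $d\geq 4$, even for uniquely ergodic subshifts. We also determine the exact extent of the failure: the groups which occur as the quotient of the range by this subgroup are precisely the countable abelian groups annihilated by $\lfloor d/2\rfloor!$. Together with the classification of crossed products by $K$-theory and traces, this shows that the crossed product always determines the action up to orbit equivalence if and only if $d\leq 3$. For each $d\geq4$ there is a single $C^*$-algebra which arises from continuum many pairwise orbit inequivalent, uniquely ergodic, free minimal actions.
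\end{abstract}

\maketitle

\section{Introduction}

One reason for classifying the $C^*$-algebras of minimal dynamical systems is the hope of learning something about the systems themselves. The model is the work of Giordano, Putnam and Skau \cite{GPS}. Two minimal homeomorphisms of the Cantor set have isomorphic crossed products exactly when they are strongly orbit equivalent, and their orbit equivalence class is recorded by the values which the traces take on $K_0$. The dynamical half of this theory was extended to free minimal $\Z^d$-actions by Giordano, Matui, Putnam and Skau \cite{GMPS}, who classified such actions up to orbit equivalence by the values of the invariant measures on clopen sets.

The operator algebraic half has been extended even further. Building on work of Lin and Phillips \cite{LP}, Strung and Winter \cite{SW} classified the crossed products of uniquely ergodic minimal homeomorphisms by their ordered $K$-groups, up to tensoring with the Jiang--Su algebra $\mathcal Z$. Absorption of $\mathcal Z$ was established for finite dimensional spaces by Toms and Winter \cite{TW}, for mean dimension zero by Elliott and Niu \cite{EN}, and for $\Z^d$-actions by Szab\'o \cite{Sza}. It is now known for free minimal actions of all countably infinite amenable groups on finite dimensional spaces \cite{GL}. In view of the general classification theorem \cite{GLN,EGLN,TWW}, all these algebras are determined by $K$-theory and traces. What remains is to understand what this invariant says about the dynamics.

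For a single homeomorphism, the bridge is Putnam's orbit breaking subalgebra \cite{Put}. It has the same $K_0$-group as the crossed product, a fact which is also essential in \cite{SW}. On the Cantor set it follows that the trace of any projection is an integer combination of measures of clopen sets. The corresponding statement for $\Z^d$ is Bellissard's \emph{gap labelling conjecture} \cite{Bel,BHZ}. Its name comes from solid state physics, where it predicts that the integrated density of states of an aperiodic medium, at an energy in a spectral gap, is an integer combination of patch frequencies. The conjecture was proved for $d=2$ by van Elst \cite{vE} and for $d=3$ by Bellissard, Kellendonk and Legrand \cite{BKL}.

Proofs for all $d$ were published in \cite{BBG}, \cite{BO} and \cite{KP}, and the statement is often quoted as a theorem. These arguments have two ingredients. The first is an index theorem, which is not in doubt and which we shall use as well. The second is an integrality statement for the top dimensional part of the Chern character on the suspension of the action. Akkermans, Don, Rosenberg and Schochet \cite{ADRS} have pointed out that this second step is justified only for $d\leq3$. To our knowledge, the conjecture has been open in higher dimensions. Deeley \cite{Dee} has found a different integral discrepancy between $K$-theory and homology, for actions of fundamental groups of flat manifolds.

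In this paper we show that the gap labelling conjecture is false in every dimension $d\geq4$. Call the quotient of the range of the trace by the group of frequencies the \emph{defect}. Our main theorem, Theorem~\ref{main}, says that the defects of free, minimal, uniquely ergodic $\Z^d$-actions on the Cantor set are exactly the countable abelian groups annihilated by $\lfloor d/2\rfloor!$. It also provides a counterexample which is a subshift, so the failure occurs for aperiodic repetitive tilings with finite local complexity and uniform patch frequencies.

As an application, we decide for which $d$ the crossed product remembers the orbits. For $d\leq3$, isomorphism of crossed products implies orbit equivalence; this is a consequence of known results. For every $d\geq4$ we obtain continuum many actions, no two of them orbit equivalent, all with the same crossed product (Corollary~\ref{classification}).

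The paper proceeds as follows. Section~\ref{prelim} fixes notation and states the results we quote. Section~\ref{strategy} describes the idea of the construction and the origins of its ingredients. The main theorem is proved in Section~\ref{results}. Section~\ref{outlook} contains the consequences for classification and some further remarks.

\section{Preliminaries}\label{prelim}

By a \emph{$\Z^d$-system} we mean a nonempty compact, metrizable, totally disconnected space $X$ together with an action $\alpha$ of $\Z^d$ by homeomorphisms. We write $A(X)=C(X)\rtimes_\alpha\Z^d$. The system is \emph{strictly ergodic} if it is minimal and has only one invariant probability measure. If the system is free and minimal, then $X$ is a Cantor set and every invariant probability measure is nonatomic and has full support. An invariant probability measure $\mu$ induces a tracial state $\tau_\mu$ on $A(X)$, and for free actions all tracial states are of this form.

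\begin{definition}\label{def}
Let $X$ be a $\Z^d$-system with an invariant probability measure $\mu$. Its \emph{frequency module} and its group of \emph{gap labels} are
\[
\Fr(X,\mu)=\Big\{\int F\,d\mu \;\Big|\; F\in C(X,\Z)\Big\}\quad\text{and}\quad \Gap(X,\mu)=(\tau_\mu)_*(K_0(A(X))).
\]
The first of these countable subgroups of $\R$ is contained in the second. The quotient $\Def(X,\mu)=\Gap(X,\mu)/\Fr(X,\mu)$ is the \emph{defect}. We omit $\mu$ from the notation when it is unique.
\end{definition}

The gap labelling conjecture is the assertion that the defect vanishes for all free minimal systems. Note that the frequencies and the gap labels of a factor are contained in those of the system itself.

The suspension $\Omega_X$ is the quotient of $X\times\R^d$ by the relation $(x,t+z)\sim(\alpha^z(x),t)$, $z\in\Z^d$. We use \v Cech cohomology throughout. Let $\Omega_X'$ be the image of the set of pairs $(x,t)$ for which some coordinate of $t$ is an integer. Its complement is $X\times(0,1)^d$, so $H^d(\Omega_X,\Omega_X';\Z)=C(X,\Z)$. The resulting map $C(X,\Z)\to H^d(\Omega_X;\Z)$ is surjective, and its kernel is generated by the functions $F-F\circ\alpha^z$. Integration against $\mu$ therefore defines a homomorphism
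\[
\langle\,\cdot\,,\mu\rangle:H^d(\Omega_X;\Q)\to\R,
\]
the pairing with the Ruelle--Sullivan current. It maps the integral classes onto $\Fr(X,\mu)$.

The index theorem we need is due to Connes \cite{Con80,Con81}; for the present formulation see \cite{BO}, \cite{KP} and \cite{MS}. It states that there is an isomorphism $\Psi:K^d(\Omega_X)\to K_0(A(X))$, natural in $X$, such that
\begin{equation}\label{index}
(\tau_\mu)_*(\Psi(\xi))=\langle\ch_{[d]}(\xi),\mu\rangle
\end{equation}
for every $\xi\in K^d(\Omega_X)$ and every invariant probability measure $\mu$. Here $\ch_{[d]}(\xi)\in H^d(\Omega_X;\Q)$ is the component of the Chern character in degree $d$.

Two classification theorems will be used in Section~\ref{outlook}. First, if $X$ is free and minimal, then $A(X)$ is simple, satisfies the UCT and has finite nuclear dimension \cite{Sza}. By \cite{GLN,EGLN,TWW} (see also \cite{CGSTW}), two free strictly ergodic systems therefore have isomorphic crossed products as soon as the $K_1$-groups are isomorphic and there is an isomorphism of $K_0$-groups preserving the class of the unit and the trace.

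Second, an \emph{orbit equivalence} is a homeomorphism which maps orbits onto orbits. It carries invariant measures to invariant measures, so the frequency module is an orbit equivalence invariant of strictly ergodic systems. For a free minimal system $X$, let $D_m(X)$ be the group of all functions $\mu\mapsto\int F\,d\mu$, $F\in C(X,\Z)$, on the simplex of invariant probability measures. Its positive cone consists of zero and the strictly positive functions, and its order unit is $1$. By \cite{GMPS}, two free minimal systems are orbit equivalent if and only if these ordered groups with order unit are isomorphic. (For this description of the positive cone, use \cite{GW} and the fact, also from \cite{GMPS}, that the system is orbit equivalent to a $\Z$-action.)

\section{Strategy}\label{strategy}

Suppose that $d=2n$. If $u\in H^2(\Omega_X;\Z)$ is the Chern class of a line bundle, then by \eqref{index} the number $\langle u^n,\mu\rangle/n!$ is a gap label. We want a system in which $\langle u^n,\mu\rangle$ is not divisible in the frequency module. Periodic systems cannot have this property, because on a torus $u^n$ is always divisible by $n!$. On $\mathbb{CP}^n$, on the other hand, the $n$-th power of the generator of $H^2$ is not divisible at all.

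We therefore start from a subshift of finite type $\Sigma$ whose points are discretized maps from $\R^d$ to $\mathbb{CP}^n$. On $\Sigma$, the class $u^n$ is represented by a local degree function $q$. Although the total degree of every periodic point is a multiple of $n!$, this divisibility has no local explanation. Indeed, the key Lemma~\ref{congruence} produces an integer combination of periodic points in which every local pattern occurs a multiple of $n!$ times, while the total degree is exactly $n!$. So if $e$ is not a multiple of $n!$ and $F$ is a continuous integer valued function, then $eq-n!F$ has nonzero average on some periodic orbit.

The difficulty is to retain this property in a strictly ergodic system. Lemma~\ref{substitution} provides a substitution of $\Sigma$ whose image consists of points that agree almost everywhere with a prescribed periodic point. Up to homotopy, the substitution only shifts $u$ by a class from the torus, and Lemma~\ref{congruence} is insensitive to such shifts. We can thus apply the two lemmas alternately, ruling out one function $F$ at each step, and pass to an inverse limit. This is done in Lemma~\ref{system}. Finally, by doubling countably many orbits we can turn any prescribed gap labels into frequencies. This changes the $K$-theory in a way which does not depend on the labels chosen (Lemma~\ref{doubling}), and it gives both the full list of defects and the application to classification.

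Some of the ingredients have a long history. The bound in Lemma~\ref{bound} is the standard bound for the denominators of the Chern character, and for $d\leq3$ it is the argument of \cite{ADRS}. The complex in Lemma~\ref{substitution} is of the type introduced by Anderson and Putnam \cite{AP}. The use of germs and general position in Lemma~\ref{congruence} is in the spirit of the theory of classifying spaces for foliations \cite{Seg}. Doubling orbits goes back to Denjoy, and changing the $K$-theory of a minimal system by blowing up orbits is a technique of Deeley, Putnam and Strung \cite{DPS}.

\section{Main Results}\label{results}

\begin{lemma}\label{bound}
Let $X$ be a $\Z^d$-system and put $n=\lfloor d/2\rfloor$. For every $\kappa\in K_0(A(X))$ there is $F\in C(X,\Z)$ such that $n!\,(\tau_\mu)_*(\kappa)=\int F\,d\mu$ for all invariant probability measures $\mu$.
\end{lemma}

\begin{proof}
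By \eqref{index} it suffices to see that $n!\ch_{[d]}(\xi)$ is integral for all $\xi\in K^d(\Omega_X)$. By Newton's formula, $k!$ times the component of degree $2k$ of the Chern character equals $\pm k\,c_k$ plus an integer combination of products of lower Chern classes. If $d=2n$, take $k=n$. If $d=2n+1$, regard $\xi$ as an element of $K^0$ of the reduced suspension of $\Omega_X\sqcup\{\ast\}$ and take $k=n+1$. Products vanish in the reduced cohomology of a suspension, so $n!$ times the top component is $\pm c_{n+1}$.
\end{proof}

For the next two lemmas, let $d=2n$, $\T^d=\R^d/\Z^d$ and $W=\mathbb{CP}^n$. Let $u\in H^2(W;\Z)$ be a generator, and orient $W$ so that $\langle u^n,[W]\rangle=1$. For a CW complex $B$ of dimension at most $d$, the map $g\mapsto g^*u$ is a bijection from homotopy classes of maps $B\to W$ onto $H^2(B;\Z)$. For $b\in H^2(\T^d;\Z)$ we abbreviate
\[
\deg(b)=\langle b^n,[\T^d]\rangle.
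\]

Fix a triangulation of $W$, with vertex set $V$. A \emph{configuration} is a map $c:\Z^d\to V$ whose values at the corners of each unit cube lie in a common simplex. The configurations form a subshift $\Sigma$, with action $(\sigma^zc)(y)=c(y+z)$. Multilinear interpolation on each unit cube extends a configuration $c$ to a continuous map $\bar c:\R^d\to W$. We say that $c$ is \emph{$P$-periodic} if it is fixed by $P\Z^d$. In this case we write $b_P(c)\in H^2(\T^d;\Z)$ for the pullback of $u$ under $t\mapsto\bar c(Pt)$, and we put
\[
S_P(F,c)=\sum_{z\in\{0,\dots,P-1\}^d}F(\sigma^zc)\qquad(F\in C(\Sigma,\Z)).
\]

Choose a point $w_*\in W$ which does not lie in the image of the boundary of the unit cube under any of the maps $\bar c$. This is possible because only finitely many polynomial images of $(d-1)$-dimensional cubes have to be avoided. Let $q(c)\in\Z$ be the degree of $\bar c|_{[0,1]^d}$ over $w_*$. Then $q\in C(\Sigma,\Z)$. The map $(c,t)\mapsto\bar c(t)$ induces a map of pairs $(\Omega_\Sigma,\Omega'_\Sigma)\to(W,W\setminus\{w_*\})$, so $q$ represents the pullback of $u^n$ to $\Omega_\Sigma$. By additivity of the degree,
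\begin{equation}\label{degree}
S_P(q,c)=\deg(b_P(c))
\end{equation}
for every $P$-periodic configuration $c$.

We also need to pass from continuous maps to configurations. For each $w\in W$ fix a vertex $v(w)$ at which the barycentric coordinate of $w$ is largest. For $g:\R^d\to W$ and $N\in\N$, define
\[
g^{(N)}(z)=v(g(z/N))\qquad(z\in\Z^d).
\]
Suppose that $g$ is uniformly continuous and that $N$ is large, in terms of its modulus of continuity. If $z$ is a corner of a unit cube containing $Nt$, then $g^{(N)}(z)$ is a vertex of the smallest simplex containing $g(t)$. Hence $g^{(N)}$ is a configuration, and $t\mapsto\overline{g^{(N)}}(Nt)$ is joined to $g$ by the linear homotopy. In particular, if $g$ is a map on $\T^d$ and $N$ is large, then $g^{(N)}$ is $N$-periodic and $b_N(g^{(N)})=g^*u$.

\begin{lemma}\label{congruence}
There are continuous maps $g_1,\dots,g_r:\T^d\to W$ and integers $a_1,\dots,a_r$ with $\sum_sa_s=0$ such that
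\begin{enumerate}
\item[\textup{(i)}] $\sum_s a_s\deg(b+g_s^*u)=n!$ for every $b\in H^2(\T^d;\Z)$,
\item[\textup{(ii)}] for every $F\in C(\Sigma,\Z)$ and all sufficiently large $N$, the integer $\sum_sa_sS_N(F,g_s^{(N)})$ is divisible by $n!$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_1,\dots,t_d$ be the standard basis of $H^1(\T^d;\Z)$ and put $\epsilon_j=t_{2j-1}t_{2j}$. For $J\subset\{1,\dots,n\}$, set $\epsilon_J=\sum_{j\in J}\epsilon_j$ and $a_J=(-1)^{n-|J|}$, and choose $h_J:\T^d\to W$ with $h_J^*u=\epsilon_J$. Taking $n$-fold finite differences, we have for every $b\in H^2(\T^d;\Z)$
\begin{equation}\label{differences}
\sum_Ja_J(b+\epsilon_J)^k=\begin{cases}0&\text{if }0\leq k<n,\\ n!\,t_1\cdots t_d&\text{if }k=n.\end{cases}
\end{equation}
The group $H^d(\T^d\times W;\Z)$ is spanned by the classes $t\times u^k$ with $t\in H^{d-2k}(\T^d;\Z)$. By \eqref{differences}, each of them takes a value divisible by $n!$ on
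\[
\sum_Ja_J(\id,h_J)_*[\T^d]\in H_d(\T^d\times W;\Z).
\]
Since the homology of $\T^d\times W$ is free, this homology class is divisible by $n!$.

Take simplicial approximations of the maps $(\id,h_J)$ and attach their mapping cylinders to $\T^d\times W$. We obtain a finite simplicial complex $K$, containing disjoint affinely triangulated copies $T_J$ of $\T^d$, and a homotopy equivalence $(p,h):K\to\T^d\times W$ which restricts to $(\id,h_J)$ on $T_J$. Subdivide $K$ so that $p$ maps each simplex to a set of small diameter. There are simplicial chains $\zeta\in C_d(K;\Z)$ and $\eta=\sum_\Delta\eta_\Delta\Delta\in C_{d+1}(K;\Z)$ with
\begin{equation}\label{chain}
\sum_Ja_J[T_J]-\partial\eta=n!\,\zeta.
\end{equation}

Perturb the images under $p$ of the vertices of $K$ slightly and generically, and extend affinely over each simplex, using local charts of $\T^d$. This gives a map $f:K\to\T^d$ with the following properties:
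\begin{enumerate}
\item[(a)] $f$ is injective on each simplex of dimension at most $d$;
\item[(b)] $f|_{T_J}$ is a homeomorphism onto $\T^d$, homotopic to the identity;
\item[(c)] the image of the $(d-1)$-skeleton contains no point of $\Q^d/\Z^d$.
\end{enumerate}
Orient each $d$-simplex so that $f$ preserves its orientation. Then $[T_J]$ is the sum of the $d$-simplices of $T_J$.

Next we construct, for each simplex $\rho$ of dimension at most $d$, a continuous map $r_\rho:\T^d\to\rho$ such that
\begin{equation}\label{germs}
r_\rho=r_{\rho'}\text{ on a neighbourhood of }f(\rho')\text{, for every face }\rho'\text{ of }\rho.
\end{equation}
Suppose that such maps are given for all simplices of a subcomplex $L$ on which $f$ is injective. For simplices $\rho,\rho'$ of $L$ we have $f(\rho)\cap f(\rho')=f(\rho\cap\rho')$, and $r_\rho=r_{\rho'}$ near this set. By compactness, the $r_\rho$ therefore patch together to a continuous map $r_L$ from a closed neighbourhood of $f(L)$ to $L$, which agrees with $r_\rho$ near $f(\rho)$ for each $\rho$ in $L$. The construction now goes by induction on the dimension: apply this observation to $L=\partial\rho$, and extend $r_L$ to a map from $\T^d$ to the convex set $\rho$ by Tietze's theorem.

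Applying the same observation to $L=T_J$, we obtain a map $r_J:\T^d\to T_J$. The composition $r_J\circ f$ maps each simplex of $T_J$ to itself, so it is homotopic to the identity. By (b), the map $g_J=h\circ r_J$ is homotopic to $h_J$, and so $g_J^*u=\epsilon_J$.

Now let $\Delta$ be an oriented $(d+1)$-simplex. Its image $f(\Delta)$ is a convex polytope, and the fibres of $f|_\Delta$ are parallel segments. By (a), no facet of $\Delta$ is parallel to these segments. Let $L^+$ and $L^-$ be the unions of the facets which occur in $\partial\Delta$ with sign $+1$ and $-1$, respectively. One of them consists of the upper endpoints of the fibres and the other of the lower endpoints, so $f$ maps each homeomorphically onto $f(\Delta)$. A fibre over the boundary of $f(\Delta)$ lies in a facet, so it is a single point, and this point belongs to $L^+\cap L^-$. Hence $r_{L^+}$ and $r_{L^-}$ agree near the boundary of $f(\Delta)$. We may therefore choose continuous maps $r_\Delta^\pm:\T^d\to\Delta$ such that $r_\Delta^\pm=r_{L^\pm}$ near $f(\Delta)$, and such that $r^+_\Delta=r^-_\Delta$ on a neighbourhood of the complement of the interior of $f(\Delta)$. Put $g_\Delta^\pm=h\circ r_\Delta^\pm$. These maps are null homotopic, since they factor through $\Delta$.

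The maps $g_s$ of the lemma are the $g_J$, with coefficients $a_J$, and the $g_\Delta^\pm$, with coefficients $\mp\eta_\Delta$. The contributions of $g_\Delta^+$ and $g^-_\Delta$ to $\sum_s a_s$ and to the sum in (i) cancel. Thus $\sum_sa_s=0$ and (i) both follow from \eqref{differences}.

To prove (ii), let $F\in C(\Sigma,\Z)$. For large $N$, define a homomorphism $\Phi:C_d(K;\Z)\to\Z$ by
\[
\Phi(\rho)=\sum_{\substack{z\in\{0,\dots,N-1\}^d\\ z/N\in f(\rho)}}F\big(\sigma^z(h\circ r_\rho)^{(N)}\big).
\]
The function $F$ depends on only finitely many coordinates. So if $g:\T^d\to W$ agrees with $h\circ r_\rho$ near $f(\rho)$, then for large $N$ we may replace $h\circ r_\rho$ by $g$ in this sum. By (b) and (c), each point $z/N$ lies in the image of exactly one $d$-simplex of $T_J$. Likewise, each point $z/N$ in $f(\Delta)$ lies in the image of exactly one $d$-simplex of $L^+$ and exactly one of $L^-$, while the points outside $f(\Delta)$ contribute equally to the sums for $g_\Delta^+$ and $g_\Delta^-$. For all large $N$ we conclude that
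\[
\Phi([T_J])=S_N(F,g_J^{(N)}),\qquad
\Phi(\partial\Delta)=S_N\big(F,(g_\Delta^+)^{(N)}\big)-S_N\big(F,(g_\Delta^-)^{(N)}\big).
\]
Applying $\Phi$ to \eqref{chain} gives $\sum_sa_sS_N(F,g_s^{(N)})=n!\,\Phi(\zeta)$, as required.
\end{proof}

The next lemma allows us to prescribe the statistics of a configuration without losing its topological information.

\begin{lemma}\label{substitution}
Let $g:\T^d\to W$ be continuous. For all sufficiently large $N$ and every $M\in\N$, there is a continuous map $\theta:\Sigma\to\Sigma$ such that
\begin{enumerate}
\item[\textup{(i)}] $\theta\circ\sigma^z=\sigma^{NMz}\circ\theta$ for all $z\in\Z^d$,
\item[\textup{(ii)}] $\theta(c)$ agrees with $g^{(N)}$ on $\{0,\dots,N(M-1)\}^d$ for every $c\in\Sigma$,
\item[\textup{(iii)}] $b_{NMP}(\theta(c))=b_P(c)+(MP)^2g^*u$ for every $P$-periodic $c\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be the finite cubical complex with one cell $[0,1]^I$ for each subset $I\subset\{1,\dots,d\}$ and each labelling $\{0,1\}^I\to V$ with values in a common simplex. Each face of a cell is identified with the cell given by the restricted labelling. Forgetting the labels defines a map $\pi:B\to\T^d$, and interpolating them defines a map $\iota:B\to W$. A configuration $c$ determines a map $\hat c:\R^d\to B$ such that $\iota\circ\hat c=\bar c$ and $\pi\circ\hat c$ is the quotient map. For $v\in V$, the cells with constant labelling $v$ form a subcomplex $B_v$. These subcomplexes are disjoint, $\pi$ maps each homeomorphically onto $\T^d$, and $\iota$ is constant on each.

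Since $B$ has dimension $d$, there is a map $G:B\to W$ with
\[
G^*u=\iota^*u+\pi^*g^*u.
\]
Its restriction to $B_v$ is homotopic to $g\circ\pi$. By the homotopy extension property we may assume that $G=g\circ\pi$ on every $B_v$. The maps $G\circ\hat c$, $c\in\Sigma$, have a common modulus of continuity. Choose $N$ so large that the remarks preceding Lemma~\ref{congruence} apply to all of them.

For $c\in\Sigma$, define a stretched configuration $c_M$ by
\[
c_M(z)=c(\lfloor z_1/M\rfloor,\dots,\lfloor z_d/M\rfloor),
\]
and put $\theta(c)=(G\circ\widehat{c_M})^{(N)}$. Each coordinate of $\theta(c)$ depends on finitely many coordinates of $c$, so $\theta$ is continuous, and (i) is clear. On $\{0,\dots,M-1\}^d$ the configuration $c_M$ is constant. Hence $G\circ\widehat{c_M}=g$ on $[0,M-1]^d$, which gives (ii).

Finally, $\overline{c_M}(t)=\bar c(\phi(t_1),\dots,\phi(t_d))$, where $\phi:\R\to\R$ interpolates $j\mapsto\lfloor j/M\rfloor$ linearly. Since $\phi(t+M)=\phi(t)+1$, we have $b_{MP}(c_M)=b_P(c)$ whenever $c$ is $P$-periodic. The class $b_{NMP}(\theta(c))$ is the pullback of $G^*u$ under the map $\T^d\to B$ given by $t\mapsto\widehat{c_M}(MPt)$. Under this map $\iota^*u$ pulls back to $b_{MP}(c_M)$, and $\pi^*g^*u$ pulls back to $(MP)^2g^*u$. This proves (iii).
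\end{proof}

\begin{lemma}\label{system}
Let $d\geq4$ and $n=\lfloor d/2\rfloor$. There are a free strictly ergodic $\Z^d$-system $X$ and elements $\gamma_1,\gamma_2,\ldots\in\Gap(X)$ with the following property. If a finite integer combination $\sum_ie_i\gamma_i$ belongs to $\Fr(X)$, then every $e_i$ is divisible by $n!$. Moreover, $\gamma_1$ is a gap label of a subshift factor of $X$.
\end{lemma}

\begin{proof}
We first treat the case $d=2n$. Let $\Sigma^\N$ carry the diagonal shift action, again denoted by $\sigma$. We call the components $c_i$ of a point $c\in\Sigma^\N$ its \emph{layers}, and we use the notation $S_P$ on $\Sigma^\N$ as well.

For $m\in\N$, let $Y_m$ be the quotient of $\Sigma^\N\times\Z^d$ by the relation $(c,mz+y)\sim(\sigma^zc,y)$. Translation in the second variable makes $Y_m$ a $\Z^d$-system which factors onto $(\Z/m\Z)^d$, and $Y_1=\Sigma^\N$. For $E\in C(Y_m,\Z)$, define $E^\flat\in C(\Sigma^\N,\Z)$ by
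\[
E^\flat(c)=\sum_{y\in\{0,\dots,m-1\}^d}E([c,y]).
\]
Invariant probability measures on $Y_m$ correspond to those on $\Sigma^\N$, in such a way that $E$ and $m^{-d}E^\flat$ have the same integral. In particular, a $P$-periodic point $c\in\Sigma^\N$ gives an invariant probability measure $\nu_c$ on $Y_m$ with
\[
\int E\,d\nu_c=(mP)^{-d}S_P(E^\flat,c).
\]
If $\theta:\Sigma^\N\to\Sigma^\N$ is continuous and $\theta\circ\sigma^z=\sigma^{Lz}\circ\theta$ for all $z$, then $[c,y]\mapsto[\theta(c),y]$ is an equivariant continuous map $Y_{mL}\to Y_m$. The pullback $E'$ of $E$ under this map satisfies
\begin{equation}\label{pullback}
(E')^\flat(c)=S_L(E^\flat,\theta(c)),
\end{equation}
where the right hand side is defined by the same sum as before, even if $\theta(c)$ is not periodic.

We will construct an inverse system $Y_{m_0}\leftarrow Y_{m_1}\leftarrow\cdots$ with $m_0=1$, whose connecting maps are of this form and are given on each layer by a map from Lemma~\ref{substitution}. We use the same symbol for a function and for its pullbacks. Let $q_i\in C(Y_1,\Z)$ be the function $c\mapsto q(c_i)$. By \eqref{degree}, \eqref{pullback} and repeated use of Lemma~\ref{substitution}(iii), there will be classes $b_{k,i}\in H^2(\T^d;\Z)$ such that, when $q_i$ is regarded as a function on $Y_{m_k}$,
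\begin{equation}\label{twist}
S_P(q_i^\flat,c)=\deg\big(b_P(c_i)+P^2b_{k,i}\big)
\end{equation}
for every $P$ and every $P$-periodic $c\in\Sigma^\N$.

Call a pair $(e,F)$ a \emph{task} if $e=(e_i)$ is a finitely supported sequence of integers, not all divisible by $n!$, and $F\in C(Y_{m_j},\Z)$ for some $j$. There are countably many tasks for each $j$. We may thus deal with one task with $j\leq k$ at step $k$, in such a way that every task is eventually treated.

Suppose that $Y_{m_0},\dots,Y_{m_k}$ have been constructed, and let $(e,F)$ be the current task. Put
\[
E=\sum_le_lq_l-n!\,F\in C(Y_{m_k},\Z),
\]
and choose $i$ such that $e_i$ is not divisible by $n!$. Fix a vertex $v_0\in V$. With $g_s$ and $a_s$ as in Lemma~\ref{congruence}, let $c^s\in\Sigma^\N$ be the point whose $i$-th layer is $g_s^{(N)}$ and whose other layers are constant with value $v_0$. Here $N$ is chosen so large that Lemma~\ref{substitution} applies to each $g_s$ and to the constant map $v_0$, and that Lemma~\ref{congruence}(ii) applies to $F^\flat$, regarded as a function of the $i$-th layer with the other layers set equal to $v_0$.

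For $l\neq i$, the number $S_N(q_l^\flat,c^s)$ does not depend on $s$, by \eqref{twist}. Since $\sum_sa_s=0$, it follows from \eqref{twist} and Lemma~\ref{congruence} that
\[
\sum_sa_sS_N(E^\flat,c^s)\in e_i\,n!+(n!)^2\Z.
\]
By the choice of $i$, this sum is nonzero. Hence there is an $s$ with $\int E\,d\nu_{c^s}\neq0$.

Given $M\geq2$, let $\theta:\Sigma^\N\to\Sigma^\N$ be the map obtained by applying Lemma~\ref{substitution} to $g_s$ on the $i$-th layer, and to the constant map $v_0$ on all other layers. Put $m_{k+1}=m_kNM$. For every $c$, the point $\theta(c)$ agrees with $c^s$ on $\{0,\dots,N(M-1)\}^d$. So for any fixed $E_0\in C(Y_{m_k},\Z)$,
\[
S_{NM}(E_0^\flat,\theta(c))=M^dS_N(E_0^\flat,c^s)+O(M^{d-1}),
\]
uniformly in $c$. By \eqref{pullback}, the images in $Y_{m_k}$ of all invariant probability measures on $Y_{m_{k+1}}$ converge uniformly to $\nu_{c^s}$ in the weak$^*$ topology as $M\to\infty$. We choose $M$ so large that
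\begin{enumerate}
\item[(1)] $\int E\,d\nu\neq0$ for every invariant probability measure $\nu$ on $Y_{m_{k+1}}$;
\item[(2)] for each $j\leq k$, the images of these measures in $Y_{m_j}$ form a set of diameter at most $2^{-k}$, with respect to a fixed metric for the weak$^*$ topology.
\end{enumerate}
This completes the inductive step.

The inverse limit of the $Y_{m_k}$ is a $\Z^d$-system. It is free, because it factors onto $(\Z/m_k\Z)^d$ for all $k$ and $m_k\to\infty$. By (2) it has a unique invariant probability measure $\mu$. Let $X$ be the support of $\mu$. Every nonempty closed invariant subset carries an invariant probability measure, so $X$ is minimal. Every element of $C(X,\Z)$ is pulled back from some $Y_{m_j}$. Put
\[
\gamma_i=\frac1{n!}\int q_i\,d\mu.
\]
Then (1) says that $\sum_ie_i\gamma_i\neq\int F\,d\mu$ for every task $(e,F)$, which is the required independence property.

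The $i$-th layer defines an equivariant map $X\to\Sigma$. Let $X_i$ be its image, a subshift factor of $X$. The line bundle on $W$ with Chern class $u$ pulls back to a line bundle on $\Omega_{X_i}$, and the top component of its Chern character is represented by $q/n!$. By \eqref{index}, $\gamma_i\in\Gap(X_i)\subset\Gap(X)$. This finishes the proof for even $d$.

For $d=2n+1$, let $X$ be the $\Z^{2n}$-system just constructed. Choose $\beta\in(0,1)$ outside the countable field generated by $\Gap(X)$, and let $Y$ be the Sturmian subshift with rotation number $\beta$. It is a free strictly ergodic $\Z$-system with $\Fr(Y)=\Z+\beta\Z$. The product action of $\Z^{2n}\times\Z$ on $X\times Y$ is free and strictly ergodic, and
\[
\Fr(X\times Y)=\Fr(X)+\beta\Fr(X).
\]
By the choice of $\beta$, this group meets $\Gap(X)$ in $\Fr(X)$. Since $A(X_i\times Y)=A(X_i)\otimes A(Y)$, the number $\gamma_i$ is a gap label of the subshift factor $X_i\times Y$. Thus $X\times Y$ has the required properties.
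\end{proof}

We now show that gap labels can be turned into frequencies. We write $\Z^{(\N)}$ for the free abelian group of countably infinite rank.

\begin{lemma}\label{doubling}
Let $X$ be a free strictly ergodic $\Z^d$-system, and let $\Lambda$ be a group with $\Fr(X)\subset\Lambda\subset\Gap(X)$. Then $X$ has a free strictly ergodic extension $X_\Lambda$ such that
\begin{enumerate}
\item[\textup{(i)}] $\Fr(X_\Lambda)=\Lambda$ and $\Gap(X_\Lambda)=\Gap(X)$,
\item[\textup{(ii)}] the inclusion $A(X)\subset A(X_\Lambda)$ induces an isomorphism on $K_1$, and the map it induces on $K_0$ extends to an isomorphism
\[
K_0(A(X))\oplus\Z^{(\N)}\to K_0(A(X_\Lambda))
\]
which sends $\Z^{(\N)}$ into the kernel of the trace,
\item[\textup{(iii)}] $X_\Lambda$ has a clopen subset which is not invariant under any nonzero element of $\Z^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu$ be the invariant measure. Choose a sequence $\lambda_1,\lambda_2,\ldots$ in $\Lambda\cap(0,1)$ which generates $\Lambda$ together with $1$, and choose points $x_1,x_2,\ldots\in X$ in distinct orbits.

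We claim that for each $i$ there is an open set $U_i$ with $\mu(U_i)=\lambda_i$, such that $x_i$ is the only boundary point of $U_i$ and every neighbourhood of $x_i$ meets both $U_i$ and its complement in sets of positive measure. To see this, we construct increasing clopen sets $C_j$ and decreasing clopen neighbourhoods $N_j$ of $x_i$, with $\bigcap_jN_j=\{x_i\}$ and $C_j\cap N_j=\emptyset$, such that
\[
C_{j+1}\setminus C_j\subset N_j\quad\text{and}\quad\mu(C_j)<\lambda_i<\mu(C_j)+\mu(N_j).
\]
Start with $C_0=\emptyset$ and $N_0=X$. At each step, first choose $N_{j+1}$. Since $\mu$ is nonatomic, the measures of clopen subsets of $N_j\setminus N_{j+1}$ are dense in $[0,\mu(N_j\setminus N_{j+1})]$. As $\mu(N_{j+1})>0$, one of these subsets can be added to $C_j$ so that the strict inequalities persist. The set $U_i=\bigcup_jC_j$ has the claimed properties.

Let $O$ be the union of the orbits of the $x_i$, a countable set, and write $U_{i,z}=\alpha^z(U_i)$. Consider the functions $X\setminus O\to\Z$ which are constant near every point of $X$, with the exception of finitely many points $\alpha^z(x_i)$, near each of which they are constant on $U_{i,z}$ and on its complement. These functions form a countable ring $\mathcal R$, generated by idempotents. Subtracting the jumps at the exceptional points, we see that
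\begin{equation}\label{jumps}
\mathcal R=C(X,\Z)\oplus\bigoplus_{(i,z)\in\N\times\Z^d}\Z\,1_{U_{i,z}}.
\end{equation}
Let $X_\Lambda$ be the $\Z^d$-system with $C(X_\Lambda,\Z)=\mathcal R$. It is an extension of $X$, hence free, and the factor map is one-to-one over $X\setminus O$. So $X_\Lambda$ has a unique invariant probability measure, given on $\mathcal R$ by integration against $\mu$. Every nonzero idempotent of $\mathcal R$ has positive integral. Thus this measure has full support, and $X_\Lambda$ is minimal. It follows from \eqref{jumps} that $\Fr(X_\Lambda)=\Lambda$, and that the clopen set corresponding to $1_{U_1}$ satisfies (iii).

To compute $K$-theory, let $H=\mathbb C\oplus\ell^2(\N\times\Z^d)$, with $\Z^d$ acting trivially on the first summand and by translation on the second. Let $p_0$ and $p_{i,z}$ be the rank one projections onto the standard basis vectors. Define an equivariant $*$-homomorphism
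\[
C(X)\oplus c_0(\N\times\Z^d)\to C(X_\Lambda)\otimes\mathcal K(H)
\]
by $F\mapsto F\otimes p_0$ and $\delta_{i,z}\mapsto 1_{U_{i,z}}\otimes p_{i,z}$. By \eqref{jumps}, it induces an isomorphism on $K$-theory. Applying the Pimsner--Voiculescu sequence \cite{PV} and the five lemma $d$ times, we see that the induced map of crossed products does so as well. The crossed product on the left is the direct sum of $A(X)$ and countably many copies of the compact operators. The one on the right is $A(X_\Lambda)\otimes\mathcal K(H)$. Hence the inclusion of $A(X)$ induces an isomorphism on $K_1$, and
\[
K_0(A(X_\Lambda))=K_0(A(X))\oplus\bigoplus_{i\in\N}\Z\,[1_{U_i}].
\]
Since $\lambda_i\in\Gap(X)$, there are classes $\kappa_i\in K_0(A(X))$ of trace $\lambda_i$. The elements $[1_{U_i}]-\kappa_i$ have trace zero and freely generate a complement of $K_0(A(X))$. This proves (ii), and it shows that $\Gap(X_\Lambda)=\Gap(X)$.
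\end{proof}

\begin{theorem}\label{main}
Let $d\geq1$ and $n=\lfloor d/2\rfloor$.
\begin{enumerate}
\item[\textup{(i)}] The defect of any $\Z^d$-system, with respect to any invariant probability measure, is annihilated by $n!$.
\item[\textup{(ii)}] Every countable abelian group annihilated by $n!$ is the defect of a free strictly ergodic $\Z^d$-system.
\item[\textup{(iii)}] If $d\geq4$, there is a free strictly ergodic $\Z^d$-subshift whose defect contains an element of order $n!$.
\end{enumerate}
In particular, the gap labelling conjecture holds in dimension $d$ if and only if $d\leq3$.
\end{theorem}

\begin{proof}
Statement (i) follows from Lemma~\ref{bound}. For $d\leq3$ we have $n!=1$, and an odometer proves (ii). So let $d\geq4$, and let $X$ and $\gamma_i$ be as in Lemma~\ref{system}.

By (i), $\Def(X)$ is a module over $\Z/n!\Z$, and the $\gamma_i$ form a basis of a free submodule of infinite rank. Free modules over $\Z/n!\Z$ are injective, so this submodule is a direct summand. Hence every countable abelian group $\Gamma$ annihilated by $n!$ is a quotient of $\Def(X)$. Let $\Lambda$ be the kernel of a surjection $\Gap(X)\to\Def(X)\to\Gamma$. Then $\Def(X_\Lambda)\cong\Gamma$ by Lemma~\ref{doubling}(i), which proves (ii).

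For (iii), take $\Lambda=\Fr(X)$. Let $Z$ be the subshift factor of $X_\Lambda$ generated by the subshift factor in Lemma~\ref{system} and by the clopen set in Lemma~\ref{doubling}(iii). It is strictly ergodic. If $z\in\Z^d$ fixes a point of $Z$, then by minimality it fixes every point. It then leaves this clopen set invariant, so $z=0$. Thus $Z$ is free. We have $\gamma_1\in\Gap(Z)$ and $\Fr(Z)\subset\Fr(X_\Lambda)=\Fr(X)$. Together with (i), this shows that $\gamma_1$ has order $n!$ in $\Def(Z)$.
\end{proof}

\section{Classification. Outlook.}\label{outlook}

The invariant of a crossed product sees the gap labels, while orbit equivalence sees the frequencies. Theorem~\ref{main} and Lemma~\ref{doubling} allow us to vary the latter while keeping the whole invariant fixed.

\begin{corollary}\label{classification}
\leavevmode
\begin{enumerate}
\item[\textup{(i)}] If $d\leq3$, then free minimal $\Z^d$-systems with isomorphic crossed products are orbit equivalent.
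\item[\textup{(ii)}] If $d\geq4$, there is a $C^*$-algebra $A_d$ which is the crossed product of continuum many free strictly ergodic $\Z^d$-systems, no two of which are orbit equivalent. Every countable abelian group annihilated by $\lfloor d/2\rfloor!$, including the trivial group, is the defect of a free strictly ergodic $\Z^d$-system with crossed product $A_d$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $d\leq3$. The tracial states on $A(X)$ correspond to the invariant probability measures, and by Lemma~\ref{bound} the group $D_m(X)$ is the image of $K_0(A(X))$ in the affine functions on the tracial state space. An isomorphism of crossed products therefore induces an isomorphism of the ordered groups $D_m$ preserving the order unit. Now (i) follows from \cite{GMPS}.

Let $d\geq4$, and let $X$ be as in Lemma~\ref{system}. Consider the systems $X_\Lambda$ for all groups $\Lambda$ with $\Fr(X)\subset\Lambda\subset\Gap(X)$. By Lemma~\ref{doubling}(ii), the group $K_1(A(X_\Lambda))$ does not depend on $\Lambda$ up to isomorphism. Neither does the group $K_0(A(X_\Lambda))$ together with its unit and trace. By the classification theorem recalled in Section~\ref{prelim}, all the algebras $A(X_\Lambda)$ are isomorphic to a single algebra $A_d$.

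Since $\Fr(X_\Lambda)=\Lambda$, different groups $\Lambda$ give orbit inequivalent systems. There are continuum many such groups, because $n!>1$ and so the groups $\Fr(X)+\sum_{i\in S}\Z\gamma_i$, $S\subset\N$, are distinct. The statement about defects was obtained in the proof of Theorem~\ref{main}(ii).
\end{proof}

Theorem~\ref{main} also has a direct spectral meaning. Let $Z$ be the subshift in Theorem~\ref{main}(iii). There is a projection $p\in M_r(A(Z))$, for some $r$, whose unnormalized trace does not belong to $\Fr(Z)$. Approximate $1-p$ to within $1/4$ by a self-adjoint element $h$ with finitely many Fourier coefficients, all of them locally constant. At each point of $Z$, the element $h$ defines a finite range operator on $\ell^2(\Z^d)\otimes\mathbb C^r$ whose coefficients are determined by the local patterns. The energy $1/2$ lies in a spectral gap, and the spectral projection of $h$ below it is equivalent to $p$. The integrated density of states in this gap is therefore not an integer combination of patch frequencies.

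Since our conclusion contradicts published statements, it may be worth noting that the values $\gamma_i$ in Lemma~\ref{system} can be checked without the measured index theorem. For even $d$, the class in question comes from $K_0(A(\Sigma))$, and its trace depends continuously on the invariant measure on $\Sigma$. By construction, the image of $\mu$ in $\Sigma$ is a limit of measures on periodic orbits. For a periodic orbit, \eqref{index} is the ordinary index theorem on a torus. What fails in \cite{BBG,BO,KP} is only the integrality of the top dimensional Chern character.

The examples also mark a limit to the method of orbit breaking. For a free minimal $\Z^d$-system there are large AF subalgebras coming from open AF subgroupoids, and these are enough to establish real rank zero and stable rank one \cite{Phi}. The $K_0$-group of such a subalgebra is generated by classes of clopen sets. When the defect is nonzero, no such subalgebra can map onto $K_0$ of the crossed product, even modulo infinitesimals. So the $K_0$-isomorphism used in \cite{LP} and \cite{SW} has no analogue for AF subgroupoids when $d\geq4$.

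We have not determined the full range of the invariant for $\Z^d$-actions. Nor have we found a dynamical relation which, like strong orbit equivalence for $d=1$, is equivalent to isomorphism of the crossed products. Corollary~\ref{classification} shows that for $d\geq4$ such a relation cannot be a strengthening of orbit equivalence. On the other hand, Lemma~\ref{bound} shows that isomorphic crossed products do have isomorphic groups $D_m(X)\otimes\Z[1/\lfloor d/2\rfloor!]$. It would be interesting to know which dynamical relation lies between these two.

\begin{thebibliography}{99}

\bibitem{ADRS} E. Akkermans, Y. Don, J. Rosenberg and C. L. Schochet, \emph{Relating diffraction and spectral data of aperiodic tilings: towards a Bloch theorem}, J. Geom. Phys. \textbf{165} (2021), 104217.

\bibitem{AP} J. E. Anderson and I. F. Putnam, \emph{Topological invariants for substitution tilings and their associated $C^*$-algebras}, Ergodic Theory Dynam. Systems \textbf{18} (1998), 509--537.

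\bibitem{Bel} J. Bellissard, \emph{Gap labelling theorems for Schr\"odinger operators}, in: From number theory to physics (Les Houches, 1989), Springer, 1992, 538--630.

\bibitem{BBG} J. Bellissard, R. Benedetti and J.-M. Gambaudo, \emph{Spaces of tilings, finite telescopic approximations and gap-labeling}, Comm. Math. Phys. \textbf{261} (2006), 1--41.

\bibitem{BHZ} J. Bellissard, D. J. L. Herrmann and M. Zarrouati, \emph{Hulls of aperiodic solids and gap labeling theorems}, in: Directions in mathematical quasicrystals, CRM Monogr. Ser. 13, Amer. Math. Soc., 2000, 207--258.

\bibitem{BKL} J. Bellissard, J. Kellendonk and A. Legrand, \emph{Gap-labelling for three-dimensional aperiodic solids}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{332} (2001), 521--525.

\bibitem{BO} M.-T. Benameur and H. Oyono-Oyono, \emph{Index theory for quasi-crystals. I. Computation of the gap-label group}, J. Funct. Anal. \textbf{252} (2007), 137--170.

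\bibitem{CGSTW} J. R. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \emph{Classifying $*$-homomorphisms I: unital simple nuclear $C^*$-algebras}, arXiv:2307.06480.

\bibitem{Con80} A. Connes, \emph{$C^*$-alg\`ebres et g\'eom\'etrie diff\'erentielle}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{290} (1980), A599--A604.

\bibitem{Con81} A. Connes, \emph{An analogue of the Thom isomorphism for crossed products of a $C^*$-algebra by an action of $\R$}, Adv. Math. \textbf{39} (1981), 31--55.

\bibitem{Dee} R. J. Deeley, \emph{A counterexample to the HK-conjecture that is principal}, Ergodic Theory Dynam. Systems \textbf{43} (2023), 1829--1846.

\bibitem{DPS} R. J. Deeley, I. F. Putnam and K. R. Strung, \emph{Minimal homeomorphisms and topological $K$-theory}, Groups Geom. Dyn. \textbf{17} (2023), 501--532.

\bibitem{EGLN} G. A. Elliott, G. Gong, H. Lin and Z. Niu, \emph{On the classification of simple amenable $C^*$-algebras with finite decomposition rank, II}, J. Noncommut. Geom. \textbf{19} (2025), 73--104.

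\bibitem{EN} G. A. Elliott and Z. Niu, \emph{The $C^*$-algebra of a minimal homeomorphism of zero mean dimension}, Duke Math. J. \textbf{166} (2017), 3569--3594.

\bibitem{vE} A. van Elst, \emph{Gap-labelling theorems for Schr\"odinger operators on the square and cubic lattice}, Rev. Math. Phys. \textbf{6} (1994), 319--342.

\bibitem{GMPS} T. Giordano, H. Matui, I. F. Putnam and C. F. Skau, \emph{Orbit equivalence for Cantor minimal $\Z^d$-systems}, Invent. Math. \textbf{179} (2010), 119--158.

\bibitem{GPS} T. Giordano, I. F. Putnam and C. F. Skau, \emph{Topological orbit equivalence and $C^*$-crossed products}, J. Reine Angew. Math. \textbf{469} (1995), 51--111.

\bibitem{GL} E. Glasner and C. Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.

\bibitem{GW} E. Glasner and B. Weiss, \emph{Weak orbit equivalence of Cantor minimal systems}, Internat. J. Math. \textbf{6} (1995), 559--579.

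\bibitem{GLN} G. Gong, H. Lin and Z. Niu, \emph{A classification of finite simple amenable $\mathcal Z$-stable $C^*$-algebras, I and II}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{42} (2020), 63--450 and 451--539.

\bibitem{KP} J. Kaminker and I. F. Putnam, \emph{A proof of the gap labeling conjecture}, Michigan Math. J. \textbf{51} (2003), 537--546.

\bibitem{LP} H. Lin and N. C. Phillips, \emph{Crossed products by minimal homeomorphisms}, J. Reine Angew. Math. \textbf{641} (2010), 95--122.

\bibitem{MS} C. C. Moore and C. L. Schochet, \emph{Global analysis on foliated spaces}, second edition, MSRI Publications 9, Cambridge University Press, 2006.

\bibitem{Phi} N. C. Phillips, \emph{Crossed products of the Cantor set by free minimal actions of $\Z^d$}, Comm. Math. Phys. \textbf{256} (2005), 1--42.

\bibitem{PV} M. Pimsner and D. Voiculescu, \emph{Exact sequences for $K$-groups and Ext-groups of certain cross-product $C^*$-algebras}, J. Operator Theory \textbf{4} (1980), 93--118.

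\bibitem{Put} I. F. Putnam, \emph{The $C^*$-algebras associated with minimal homeomorphisms of the Cantor set}, Pacific J. Math. \textbf{136} (1989), 329--353.

\bibitem{Seg} G. Segal, \emph{Classifying spaces related to foliations}, Topology \textbf{17} (1978), 367--382.

\bibitem{SW} K. R. Strung and W. Winter, \emph{Minimal dynamics and $\mathcal Z$-stable classification}, Internat. J. Math. \textbf{22} (2011), 1--23.

\bibitem{Sza} G. Szab\'o, \emph{The Rokhlin dimension of topological $\Z^m$-actions}, Proc. Lond. Math. Soc. (3) \textbf{110} (2015), 673--694.

\bibitem{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. (2) \textbf{185} (2017), 229--284.

\bibitem{TW} A. S. Toms and W. Winter, \emph{Minimal dynamics and $K$-theoretic rigidity: Elliott's conjecture}, Geom. Funct. Anal. \textbf{23} (2013), 467--481.

\end{thebibliography}

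\end{document}
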